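\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title[The repulsive Hartree equation in $L^2$]{Decay and Scattering in $L^2$ for the Repulsive Hartree Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Hartree equation $i\partial_tu+\Delta u=(K*|u|^2)u$, $u(0)=u_0\in L^2(\R^N)$, $N\ge3$, where $K\ge0$ is radial and nonincreasing and $|\nabla K(x)|\lesssim|x|^{-\gamma-1}$, $0<\gamma<2$. No smallness, symmetry, regularity or localization is required of $u_0$. For $\gamma>1$ we prove a global interaction Morawetz estimate whose bound involves the mass alone. If moreover $K(x)=o(|x|^{-2})$ at infinity, as for the Yukawa potential, we deduce that every solution scatters in $L^2$. This extends to finite mass the asymptotic completeness known in the energy space. For $K(x)=|x|^{-\gamma}$, $1<\gamma<2$, we show that every solution decays and has an asymptotic velocity distribution. For $0<\gamma\le1$ we obtain decay in time average. The proofs rest on a Morawetz identity in which translations take the place of derivatives.
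\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the behavior for large time of the solutions of the Hartree equation
\begin{equation}\label{H}
i\partial_tu+\Delta u=(K*|u|^2)u,
\end{equation}
with initial value
\begin{equation}\label{data}
u(0,\cdot)=u_0\in L^2(\R^N).
\end{equation}
The unknown $u(t,x)$ is complex valued, $t\in\R$, $x\in\R^N$ and $N\ge3$. The potential $K$ is repulsive. The main examples are
$$K(x)=|x|^{-1}e^{-|x|},\qquad K(x)=(1+|x|^2)^{-b/2},\qquad K(x)=|x|^{-\gamma},$$
with $b>0$ and $0<\gamma<2$.

Equation \eqref{H} is the mean field equation for bosons interacting through $K$. For the potentials above it is globally well posed in $L^2$, because the mass is conserved; see \cite{Caz}. This argument gives no information as $t\to\infty$, and the large data scattering theory has been developed in smaller spaces.

For $K(x)=|x|^{-\gamma}$ and data in $\Sigma=\{\varphi\in H^1:\ |x|\varphi\in L^2\}$, Hayashi and Tsutsumi \cite{HT} proved scattering in $\Sigma$ when $4/3<\gamma<\min(4,N)$, and in $L^2$ when $1<\gamma\le4/3$. Modified scattering for data in $\Sigma$, with $N=3$ and $\gamma=1$, was recently obtained by Xie \cite{Xie}. In the energy space $H^1$, asymptotic completeness was proved by Ginibre and Velo \cite{GV1,GV2} for a class of radial nonincreasing potentials decaying faster than $|x|^{-2}$; see also Nakanishi \cite{Nak}. Miao, Xu and Zhao \cite{MXZ1} went below the energy space for $K(x)=|x|^{-\gamma}$, $2<\gamma<3$, with data in $H^s$ for a range of positive $s$.

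For general data in $L^2$, the only large data scattering result that we know of concerns the scale invariant potential $|x|^{-2}$. It is due to Ma, Miao, Rosenzweig and Zheng \cite{MMRZ}, after the radial case \cite{MXZ2} and Dodson's work \cite{Dod} on the mass-critical Schr\"odinger equation. For other potentials, even smooth and compactly supported ones, the question of what an arbitrary finite mass solution does for large time has to our knowledge remained open. The difficulty is that the Morawetz estimates involve the momentum, which may be infinite.

Our first aim is to prove asymptotic completeness in $L^2$ for potentials which are less singular than $|x|^{-2}$ at the origin and smaller than $|x|^{-2}$ at infinity. Our second aim is to describe all the $L^2$ solutions when $K$ decays more slowly.

The following notion is used in the statements.

\begin{definition}[Admissible pair]
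A pair $(r,p)$ is called admissible if $2\le p\le 2N/(N-2)$ and $2/r+N/p=N/2$.
\end{definition}

A solution of \eqref{H}--\eqref{data} always means the global solution of
\begin{equation}\label{int}
u(t)=e^{it\Delta}u_0-i\int_0^te^{i(t-t')\Delta}\big[(K*|u|^2)u\big](t')\,dt'
\end{equation}
given by Proposition \ref{local} below. We write
$$\rho=|u|^2,\qquad V=K*\rho,\qquad M=\|u_0\|_{L^2}^2.$$
The hypotheses on the potential are the following, where $A>0$ and $0<\gamma<2$.
\begin{itemize}
\item[$(K_1)$] $K(x)=\kappa(|x|)$, where $\kappa$ is locally Lipschitz and nonincreasing on $(0,\infty)$ and tends to $0$ at infinity.
\item[$(K_2)$] $|\nabla K(x)|\le A|x|^{-\gamma-1}$ for almost every $x$.
\item[$(K_3)$] $|x|^2K(x)\to0$ as $|x|\to\infty$.
\end{itemize}
The first two imply $0\le K(x)\le A\gamma^{-1}|x|^{-\gamma}$.

Our main result is the following.

\begin{theorem}[Scattering in $L^2$]\label{T1}
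Let $N\ge3$ and let $K$ satisfy $(K_1)$, $(K_2)$ for some $1<\gamma<2$, and $(K_3)$. Let $u_0\in L^2(\R^N)$ and let $u$ be the solution of \eqref{H}--\eqref{data}. Then
$$\|u\|_{L^r(\R;L^p(\R^N))}\le C(K,M)$$
for every admissible pair $(r,p)$, and there exist $\varphi^\pm\in L^2(\R^N)$ such that
$$\lim_{t\to\pm\infty}\|u(t)-e^{it\Delta}\varphi^\pm\|_{L^2(\R^N)}=0.$$
\end{theorem}

\begin{remark}\leavevmode
\begin{itemize}
\item[1)] The theorem applies to $|x|^{-b}e^{-|x|}$ for $0\le b<2$, and so to the Yukawa potential. It also applies to $(1+|x|^2)^{-b/2}$ for $b>2$, and to every Lipschitz, radial, nonincreasing potential with compact support.
\item[2)] In \cite{GV1,GV2,Nak} the data are in $H^1$. Those papers allow stronger singularities of $K$, for which $L^2$ is supercritical.
\end{itemize}
\end{remark}

Theorem \ref{T1} is deduced from the next estimate, which does not require $(K_3)$.

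\begin{theorem}[Global space-time estimate]\label{T2}
Let $N\ge3$ and let $K$ satisfy $(K_1)$ and $(K_2)$ with $1<\gamma<2$. There is a constant $C=C(N,\gamma)$ such that every solution of \eqref{H}--\eqref{data} satisfies
\begin{equation}\label{main}
\int_\R\int_{|\xi|\le\lambda}|\xi|^{3-N}|\widehat\rho(t,\xi)|^2\,d\xi\,dt\le C\lambda M^2
\quad\text{for all }\lambda\ge C(AM)^{1/(2-\gamma)}.
\end{equation}
\end{theorem}

\begin{remark}\leavevmode
\begin{itemize}
\item[1)] The classical interaction Morawetz inequality \cite{CKSTT,CGT,PV,GV2} bounds the same integral, taken over all $\xi$, by $M^{3/2}\sup_t\|\nabla u(t)\|_{L^2}$. The bound \eqref{main} is the one satisfied by free solutions.
\item[2)] The frequency cutoff acts on $|u|^2$ and not on $u$. Hence \eqref{main} is Galilean invariant.
\item[3)] The sign of $K$ is essential, since \eqref{main} is false for a standing wave.
\end{itemize}
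\end{remark}

We now turn to potentials which need not satisfy $(K_3)$, such as $|x|^{-\gamma}$.

\begin{theorem}[Decay and asymptotic velocity]\label{T3}
Under the hypotheses of Theorem \ref{T2}, every solution of \eqref{H}--\eqref{data} has the following properties.
\begin{itemize}
\item[(i)] As $t\to\pm\infty$,
$$\sup_{y\in\R^N}\int_{|x-y|\le1}|u(t,x)|^2dx\to0\quad\text{and}\quad\|u(t)\|_{L^2+L^\infty}\to0.$$
\item[(ii)] There exist positive measures $\nu^\pm$ on $\R^N$, of total mass $M$, such that for every bounded continuous function $\chi$,
$$\lim_{t\to\pm\infty}\int\chi\Big(\frac x{2t}\Big)|u(t,x)|^2dx
=\lim_{t\to\pm\infty}\int\chi(\xi)|\widehat u(t,\xi)|^2d\xi=\int\chi\,d\nu^\pm.$$
\end{itemize}
\end{theorem}

The last result covers long-range potentials, including the Coulomb potential.

\begin{theorem}[Decay in time average]\label{T4}
Let $N\ge3$ and let $K$ satisfy $(K_1)$ and $(K_2)$ with $0<\gamma\le1$. For every $\varepsilon>0$ and $T\ge1$, every solution of \eqref{H}--\eqref{data} satisfies
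$$\int_{-T}^T\sup_{y\in\R^N}\Big(\int_{|x-y|\le1}|u(t,x)|^2dx\Big)^2dt\le C(K,M,\varepsilon)\,T^{\frac{1-\gamma}2+\varepsilon}.$$
\end{theorem}

\begin{remark}\leavevmode
\begin{itemize}
\item[1)] By Theorems \ref{T3} and \ref{T4}, the equation with $K(x)=|x|^{-\gamma}$, $0<\gamma<2$, has no nonzero solution whose orbit is precompact in $L^2$ modulo translations and Galilean transformations.
\item[2)] We do not prove strong scattering of all $L^2$ solutions for $K(x)=|x|^{-\gamma}$, $1<\gamma<2$. For $4/3<\gamma<2$, Lee \cite{Lee} has shown that this scattering problem is not analytically well posed in $L^2$. We also do not know whether \eqref{main} holds for $\gamma=1$.
\end{itemize}
\end{remark}

The closest earlier work, as regards the method, is that of Ifrim and Tataru \cite{IT} on cubic equations in one dimension; see also \cite{IMT}. We take three ideas from them. The first is to estimate the products $u(\cdot+z)\bar u$ uniformly with respect to the translation. The second is to absorb the errors in the interaction identity by these same quantities when the mass is small. The third is to reach large data by scaling. The half-space weights and the Radon transform come from Planchon and Vega \cite{PV}, and the monotonicity of $K$ is used as in \cite{GV1,GV2}.

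Our functional is obtained from that of \cite{PV} by replacing the momentum density with $u(\cdot+v)\bar u$. It is bounded by $M^2$ and obeys an exact identity. The contribution of $K$, which is not perturbative at large distances, is then split into a term with a sign and terms that can be absorbed. This requires neither a frequency decomposition of $u$ nor a normal form.

Section 2 collects the linear estimates and the local theory. Theorem \ref{T2} is proved in Section 3 and Theorem \ref{T1} in Section 4. Section 5 contains the proof of Theorem \ref{T3}, and Section 6 that of Theorem \ref{T4}.

Throughout, $\widehat f$ is the unitary Fourier transform, $\la x\ra=(1+|x|^2)^{1/2}$ and $\delta_vf=f(\cdot+v)-f$. We set $2^*=2N/(N-2)$ and $2_*=2N/(N+2)$. The symbol $\lesssim$ denotes an inequality up to a constant depending only on $N$ and $\gamma$. The time variable is often omitted.

\section{Preliminaries}

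We denote the Lorentz spaces by $L^{p,q}$. We use the inclusion $L^{2_*}\subset L^{2_*,2}$ and the H\"older inequality of O'Neil \cite{ON} in the form
\begin{equation}\label{holder}
\|fg\|_{L^{2_*,2}}\lesssim\|f\|_{L^{N/2,\infty}}\|g\|_{L^{2^*,2}}.
\end{equation}
Since $N/2>1$, the space $L^{N/2,\infty}$ is normable, and Minkowski's inequality gives
\begin{equation}\label{mink}
\big\||x|^{-2}*\rho\big\|_{L^{N/2,\infty}}\lesssim\|\rho\|_{L^1}.
\end{equation}

\begin{proposition}[{\cite[Theorem 10.1]{KT}}]\label{str}
Let $N\ge3$, let $J$ be an interval and $t_0\in J$. If $i\partial_tu+\Delta u=f+g$ on $J$, then
$$\|u\|_{L^\infty(J;L^2)}+\|u\|_{L^2(J;L^{2^*,2})}\lesssim\|u(t_0)\|_{L^2}+\|f\|_{L^2(J;L^{2_*,2})}+\|g\|_{L^1(J;L^2)}.$$
\end{proposition}

Under $(K_1)$ and $(K_2)$, splitting $K$ at $|x|=a$ gives, for every $a>0$,
\begin{equation}\label{Vinfty}
\|K*(f\bar g)\|_{L^\infty}\lesssim Aa^{2-\gamma}\|f\|_{L^{2^*}}\|g\|_{L^{2^*}}+Aa^{-\gamma}\|f\|_{L^2}\|g\|_{L^2}.
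\end{equation}
Proposition \ref{str}, \eqref{Vinfty} and the usual contraction argument yield the standard result below; see \cite[Chapters 4 and 5]{Caz}.

\begin{proposition}\label{local}
Assume $(K_1)$ and $(K_2)$. For each $u_0\in L^2$, equation \eqref{int} has a unique solution $u\in C(\R;L^2)\cap L^2_{\rm loc}(\R;L^{2^*,2})$. The mass is conserved, and $\|u\|_{L^2(t,t+1;L^{2^*,2})}\le C(K,M)$ for all $t$. The map $u_0\mapsto u$ is continuous from $L^2$ to $C([-T,T];L^2)$ for every $T$. If $u_0\in H^2$, then $u\in C(\R;H^2)\cap C^1(\R;L^2)$.
\end{proposition}

It follows from \eqref{Vinfty} that
\begin{equation}\label{Vshort}
\lim_{\tau\to0^+}\ \sup_{t\in\R}\int_t^{t+\tau}\|V(t')\|_{L^\infty}dt'=0.
\end{equation}

For $\ell>0$, the function
\begin{equation}\label{scale}
u_\ell(t,x)=\ell^{N/2}u(\ell^2t,\ell x)
\end{equation}
has mass $M$ and solves \eqref{H} with the potential $\ell^2K(\ell\,\cdot)$. This potential satisfies $(K_1)$, and $(K_2)$ with the constant $A\ell^{2-\gamma}$.

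From here to the end of Section 5 we assume $1<\gamma<2$. We put
$$H(z)=\min\big(|z|^{-\gamma},|z|^{-\gamma-2}\big),\qquad
Z=\int\min\big(|\xi|^{3-N},|\xi|^{\gamma-N}\big)|\widehat\rho(\xi)|^2d\xi.$$
Note that $\la z\ra^{-\gamma-2}\le H(z)$.

\begin{lemma}\label{LH}
For every nonnegative $\rho\in L^1$ and every $a\in\R^N$,
$$\iint H(x-y+a)\rho(x)\rho(y)\,dx\,dy\lesssim Z.$$
\end{lemma}

\begin{proof}
Regarding $H$ also as a function of $|z|$, we have
$$H(z)\lesssim\int_0^\infty H(R)e^{-|z|^2/R^2}\,\frac{dR}R,$$
as one sees by keeping only $|z|\le R\le2|z|$. By Plancherel's theorem, the integral in the statement is therefore $\lesssim\int m(\xi)|\widehat\rho(\xi)|^2d\xi$, with
$$m(\xi)=\int_0^\infty H(R)R^{N-1}e^{-R^2|\xi|^2/4}\,dR.$$
The bound $H(R)\le R^{-\gamma}$ gives $m(\xi)\lesssim|\xi|^{\gamma-N}$. Since $N\ge3$, we also have $e^{-R^2|\xi|^2/4}\lesssim(R|\xi|)^{3-N}$. Hence $m(\xi)\lesssim|\xi|^{3-N}\int_0^\infty H(R)R^2dR$, and this integral is finite because $1<\gamma<3$.
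\end{proof}

\section{Global space-time estimates}

The goal of this section is Theorem \ref{T2}. For $v\in\R^N$ we define
\begin{gather*}
w_v(x)=u(x+v)\bar u(x),\qquad \Phi_v(x,y)=u(x+v)\bar u(y+v)-u(x)\bar u(y),\\
D_v=\iint\la x-y\ra^{-\gamma}|\Phi_v(x,y)|^2dx\,dy.
\end{gather*}
Then $2|w_v|\le\rho+\rho(\cdot+v)$ and $\|w_v\|_{L^1}\le M$. Expanding the products gives the identities
\begin{align}
w_v(x)\rho(y+v)-\rho(x)w_v(y)&=\bar u(x)u(y+v)\Phi_v(x,y),\label{alg1}\\
2\re\big(w_v(x)\overline{w_v(y)}\big)&=\rho(x+v)\rho(y+v)+\rho(x)\rho(y)-|\Phi_v(x,y)|^2.\label{alg2}
\end{align}

We split $K=K^0+K^1$, where $K^1(x)=\kappa(\max(|x|,1))$, and we set $k_v=\delta_vK^1$. By $(K_1)$ and $(K_2)$, $K^1$ is radial and nonincreasing, and
\begin{equation}\label{kbound}
0\le K^0\le AH,\qquad |k_v(z)|\lesssim A\la z\ra^{-\gamma-1}\quad\text{for }|v|\le1.
\end{equation}

The first lemma replaces the principle of action and reaction. It is a fixed time statement and involves no smallness.

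\begin{lemma}\label{Lsym}
Let $u\in L^2$ with $Z<\infty$, let $|v|\le1$, and let $\chi:\R^N\to\C$ be measurable with $|\chi|\le1$. Then
\begin{multline*}
\Big|\int\chi\,(\delta_vV)\,w_v\,dx-\frac12\iint\big(\chi(x)-\chi(x')\big)k_v(x-x')\rho(x')w_v(x)\,dx\,dx'\Big|\\
\lesssim A(Z+D_v).
\end{multline*}
\end{lemma}

\begin{proof}
By \eqref{kbound} and Lemma \ref{LH} with $a\in\{0,v,-v\}$, the contribution of $K^0$ satisfies
$$\int|\delta_v(K^0*\rho)|\,|w_v|\,dx\lesssim AZ.$$
The contribution of $K^1$ is
\begin{equation}\label{P1}
P=\iint\chi(x)k_v(x-x')\rho(x')w_v(x)\,dx\,dx'.
\end{equation}
Since $K^1$ is even, $k_v(z-v)=-k_v(-z)$. Replacing $x'$ by $x'+v$ and using \eqref{alg1}, we find
\begin{align*}
P&=-\iint\chi(x)k_v(x'-x)\,w_v(x)\rho(x'+v)\,dx\,dx'\\
&=-\iint\chi(x)k_v(x'-x)\,\rho(x)w_v(x')\,dx\,dx'+E,
\end{align*}
where, by \eqref{kbound}, the Cauchy--Schwarz inequality and Lemma \ref{LH},
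$$|E|\lesssim A\iint\la x-x'\ra^{-\gamma-1}|u(x)||u(x'+v)||\Phi_v(x,x')|\,dx\,dx'\lesssim AZ^{1/2}D_v^{1/2}.$$
Exchanging $x$ and $x'$ gives
$$P=-\iint\chi(x')k_v(x-x')\rho(x')w_v(x)\,dx\,dx'+E.$$
The half-sum of this equality and \eqref{P1} proves the lemma.
\end{proof}

We now introduce the interaction functional. Let $u\in H^2$, $\omega\in\mathbb S^{N-1}$, $h\in\R$, $s\ge0$ and $v=s\omega$. We put
\begin{align*}
I(s,\omega,h)&=\im\iint_{(x-y)\cdot\omega>h}w_v(x)\overline{w_v(y)}\,dx\,dy,\\
S(s,\omega,h)&=\int_{z\cdot\omega=h}\|\delta_vw_z\|_{L^2}^2\,dz,
\end{align*}
where $dz$ is the Lebesgue measure on the hyperplane. Clearly $|I|\le M^2$. The function $(z,y)\mapsto w_z(y)$ belongs to $H^2(\R^{2N})$, so the trace theorem gives
\begin{equation}\label{Sfinite}
S(s,\omega,h)\lesssim s^2\|u\|_{H^2}^4.
\end{equation}
Since $\delta_vw_z(y)=\Phi_v(y+z,y)$, we have for every measurable $g\ge0$
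\begin{equation}\label{slice}
\iint g\big((x-y)\cdot\omega\big)|\Phi_v(x,y)|^2dx\,dy=\int_\R g(\tau)S(s,\omega,\tau)\,d\tau.
\end{equation}

\begin{lemma}\label{Lid}
Let $u\in C(\R;H^2)\cap C^1(\R;L^2)$ solve $i\partial_tu+\Delta u=Vu$ with $V$ real and bounded on compact time intervals. Then $\partial_tI=\partial_sS+\mathcal N$, where
\begin{equation}\label{N}
\mathcal N=-\re\iint\vartheta\big((x-y)\cdot\omega\big)\,\delta_vV(x)\,w_v(x)\overline{w_v(y)}\,dx\,dy
\end{equation}
and $\vartheta=\mathbf 1_{(h,\infty)}+\mathbf 1_{(-h,\infty)}-1$.
\end{lemma}

\begin{proof}
We compute separately the contributions of $\Delta u$ and of $Vu$ to $\partial_tI$.

For $x=y+z$ we have $w_v(x)\overline{w_v(y)}=w_z(y+v)\overline{w_z(y)}$. Hence
$$I=\int_{z\cdot\omega>h}\int\sin(s\,\omega\cdot\xi)\,|\widehat{w_z}(\xi)|^2d\xi\,dz.$$
The term $\Delta u$ contributes $i(2\nabla_y\cdot\nabla_z-\Delta_y)w_z$ to $\partial_tw_z$, and therefore $-2\xi\cdot\nabla_z|\widehat{w_z}|^2$ to $\partial_t|\widehat{w_z}|^2$. By the divergence theorem, its contribution to $\partial_tI$ is
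\begin{multline*}
\int_{z\cdot\omega=h}\int2(\omega\cdot\xi)\sin(s\,\omega\cdot\xi)|\widehat{w_z}|^2d\xi\,dz\\
=\partial_s\int_{z\cdot\omega=h}\int|e^{is\omega\cdot\xi}-1|^2|\widehat{w_z}|^2d\xi\,dz=\partial_sS.
\end{multline*}

The term $Vu$ contributes $-i(\delta_vV)w_v$ to $\partial_tw_v$. Its contribution to $\partial_tI$ is thus
$$-\re\iint_{(x-y)\cdot\omega>h}\big(\delta_vV(x)-\delta_vV(y)\big)w_v(x)\overline{w_v(y)}\,dx\,dy.$$
Exchanging $x$ and $y$ in the term containing $\delta_vV(y)$ gives \eqref{N}.
\end{proof}

The function $\vartheta$ is nondecreasing, satisfies $|\vartheta|\le1$, and jumps only at $\pm h$. Together with the monotonicity of $K$, this gives a lower bound for $\mathcal N$.

\begin{lemma}\label{Lsign}
Let $V=K*\rho$ and $0<s\le1$. Then
$$\mathcal N\ge-CAM\Big(Z+\int_\R\big(\la\tau\ra^{-\gamma}+\la\tau-h\ra^{-\gamma}+\la\tau+h\ra^{-\gamma}\big)S(s,\omega,\tau)\,d\tau\Big),$$
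with $C=C(N,\gamma)$.
\end{lemma}

\begin{proof}
For fixed $y$, we apply Lemma \ref{Lsym} with $\chi_y(x)=\vartheta((x-y)\cdot\omega)$. We then multiply by $\overline{w_v(y)}$ and integrate in $y$. This gives
\begin{equation}\label{Nq}
\mathcal N=\frac12\iiint q\,\rho(x')\re\big(w_v(x)\overline{w_v(y)}\big)dx\,dx'dy+O\big(AM(Z+D_v)\big),
\end{equation}
where
$$q=-\big(\chi_y(x)-\chi_y(x')\big)k_v(z),\qquad z=x-x'.$$
By \eqref{slice}, $D_v\le\int\la\tau\ra^{-\gamma}S(s,\omega,\tau)\,d\tau$. It remains to bound the triple integral from below.

We have $|z+v|^2-|z|^2=s(2z\cdot\omega+s)$. So $k_v(z)\le0$ if $z\cdot\omega\ge-s/2$, and $k_v(z)\ge0$ otherwise. Moreover $\chi_y(x)-\chi_y(x')$ is nonnegative if $z\cdot\omega\ge0$ and nonpositive otherwise. Consequently $q\ge0$ outside the slab $-s/2<z\cdot\omega<0$.

Inside the slab, $\big||z+v|^2-|z|^2\big|\le1$, so that $\big||z+v|-|z|\big|\lesssim\la z\ra^{-1}$. By $(K_2)$, $|q|\lesssim A\la z\ra^{-\gamma-2}$ there. Lemma \ref{LH} shows that the slab contributes $O(AMZ)$ to \eqref{Nq}.

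Outside the slab we use $q\ge0$ and \eqref{alg2}, which gives
$$q\re\big(w_v(x)\overline{w_v(y)}\big)\ge-\tfrac12q\,|\Phi_v(x,y)|^2.$$
Let $\tau=(x-y)\cdot\omega$. If $q\ne0$, then $h$ or $-h$ lies between $\tau$ and $\tau-z\cdot\omega$. Hence $|z|\ge\min(|\tau-h|,|\tau+h|)$, and by \eqref{kbound}
$$|q|\lesssim A\big(\la\tau-h\ra^{-\gamma}+\la\tau+h\ra^{-\gamma}\big).$$
The right-hand side is independent of $x'$. Integrating $\rho(x')$ gives the factor $M$, and \eqref{slice} finishes the proof.
\end{proof}

The next lemma shows that $S$ controls the density.

\begin{lemma}\label{Lradon}
For $u\in H^2$ and $s>0$,
$$\int\sin^2\Big(\frac{s|\xi|}2\Big)|\xi|^{1-N}|\widehat\rho(\xi)|^2d\xi\lesssim\int_{\mathbb S^{N-1}}S(s,\omega,0)\,d\omega.$$
\end{lemma}

\begin{proof}
Fix $\omega$. Let $f_p=u(p\omega+\cdot)\in L^2(\omega^\perp)$, and let $\mathcal R(p)=\|f_p\|_{L^2}^2$ be the Radon transform of $\rho$. By the Cauchy--Schwarz inequality,
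$$\|f\otimes\bar f-g\otimes\bar g\|_{L^2}^2=\|f\|_{L^2}^4+\|g\|_{L^2}^4-2|(f,g)|^2\ge\big(\|f\|_{L^2}^2-\|g\|_{L^2}^2\big)^2.$$
Therefore
$$S(s,\omega,0)=\int_\R\|f_{p+s}\otimes\bar f_{p+s}-f_p\otimes\bar f_p\|_{L^2}^2dp\ge\int_\R|\mathcal R(p+s)-\mathcal R(p)|^2dp.$$
The last integral is a positive constant times $\int_\R\sin^2(s\zeta/2)|\widehat\rho(\zeta\omega)|^2d\zeta$. Integration in $\omega$ gives the result.
\end{proof}

For an $H^2$ solution and a compact interval $J$, we define
$$\Theta(J)=\sup\Big\{\frac1s\int_JS(s,\omega,h)\,dt\ :\ 0<s\le1,\ \omega\in\mathbb S^{N-1},\ h\in\R\Big\}.$$
This number is finite by \eqref{Sfinite}. We claim that
\begin{equation}\label{ZD}
\int_J(Z+D_v)\,dt\lesssim\Theta(J)\qquad\text{for }|v|\le1.
\end{equation}
For $D_v$ this follows from \eqref{slice}, since $\gamma>1$. For $Z$, multiply the inequality of Lemma \ref{Lradon} by $s^{-\gamma}$ and integrate over $(s,t)\in(0,1)\times J$. On the left,
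$$\int_0^1\sin^2(s|\xi|/2)s^{-\gamma}ds\gtrsim\min(|\xi|^2,|\xi|^{\gamma-1}).$$
On the right, $\int_0^1s^{1-\gamma}ds$ is finite since $\gamma<2$. This proves \eqref{ZD}.

We can now close the estimate. The additional potential $W$ below is needed only in Section 6.

\begin{proposition}\label{Pmain}
There exists $\varepsilon_0=\varepsilon_0(N,\gamma)>0$ with the following property. Let $K$ satisfy $(K_1)$ and $(K_2)$ with $1<\gamma<2$. Let $W$ be real, bounded and Lipschitz, with $\|\nabla W\|_{L^\infty}\le B$. Let $u$ be an $H^2$ solution of \eqref{H} with the potential $K+W$, and let $\ell>0$ satisfy
$$AM\ell^{2-\gamma}\le\varepsilon_0.$$
Then for every compact interval $J$, every $\omega$ and $h$, and $0<s\le\ell$,
\begin{equation}\label{Sbound}
\int_JS(s,\omega,h)\,dt\le s\big(4M^2+2\ell BM^3|J|\big).
\end{equation}
Moreover,
\begin{equation}\label{rhobound}
\int_J\int_{|\xi|\le1/\ell}|\xi|^{3-N}|\widehat\rho|^2d\xi\,dt\lesssim\ell^{-1}M^2+BM^3|J|.
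\end{equation}
\end{proposition}

\begin{proof}
{\bf Step 1.} We reduce \eqref{Sbound} to the case $\ell=1$. Under the scaling \eqref{scale}, the quantities $A$, $B$ and $|J|$ become $A\ell^{2-\gamma}$, $B\ell^3$ and $\ell^{-2}|J|$. The time integral of $S(s,\omega,h)$ for $u_\ell$ equals $\ell^{-1}$ times that of $S(\ell s,\omega,\ell h)$ for $u$. So we may assume $\ell=1$ and $AM\le\varepsilon_0$.

{\bf Step 2.} For $|v|\le1$ we have $|\delta_v(W*\rho)|\le BM$. Hence $W$ contributes at most $BM^3$ to $|\mathcal N|$. By Lemma \ref{Lsign}, \eqref{ZD} and $\gamma>1$,
$$\int_J\mathcal N\,dt\ge-C_0AM\,\Theta(J)-BM^3|J|,$$
uniformly in $0<s\le1$, $\omega$ and $h$, with $C_0=C_0(N,\gamma)$.

Let $0<\sigma\le1$. We integrate the identity of Lemma \ref{Lid} over $(s,t)\in(0,\sigma)\times J$. Since $S(0,\omega,h)=0$ and $|I|\le M^2$, we get
$$\frac1\sigma\int_JS(\sigma,\omega,h)\,dt\le2M^2+C_0AM\,\Theta(J)+BM^3|J|.$$
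We choose $\varepsilon_0=1/(2C_0)$ and take the supremum over $\sigma$, $\omega$ and $h$. As $\Theta(J)$ is finite, it follows that $\Theta(J)\le4M^2+2BM^3|J|$. This is \eqref{Sbound}.

{\bf Step 3.} For $|\xi|\le1/\ell$ we have $\sin^2(\ell|\xi|/2)\gtrsim\ell^2|\xi|^2$. Thus \eqref{rhobound} follows from Lemma \ref{Lradon} and \eqref{Sbound} with $s=\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
For $u_0\in H^2$, take $W=0$ and $\ell=1/\lambda$ in \eqref{rhobound}, and let $J$ increase to $\R$. For $u_0\in L^2$, approximate $u_0$ by $H^2$ data of the same mass. By Proposition \ref{local}, the corresponding functions $\widehat\rho_n(t,\xi)$ converge pointwise to $\widehat\rho(t,\xi)$, and Fatou's lemma applies.
\end{proof}

We record the two consequences used in the next sections.

\begin{corollary}\label{Cor}
Under the hypotheses of Theorem \ref{T2}, every $L^2$ solution satisfies the following.
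\begin{itemize}
\item[(i)] $\displaystyle\int_\R(Z+D_v)\,dt\le C(N,\gamma,A,M)$ for all $|v|\le1$.
\item[(ii)] For all $t\in\R$ and $v\in\R^N$,
$$\Big|\|\delta_vu(t)\|_{L^2}^2-\|\delta_vu_0\|_{L^2}^2\Big|\lesssim AM^2|v|^{2-\gamma}.$$
\end{itemize}
\end{corollary}

\begin{proof}
By approximation and Fatou's lemma, it is enough to treat $H^2$ solutions.

(i) Let $n\ge1$ be an integer with $AMn^{\gamma-2}\le\varepsilon_0$. The function $\delta_vw_z$ is a sum of $n$ translates of $\delta_{v/n}w_z$. Hence $S(s,\omega,h)\le n^2S(s/n,\omega,h)$. By \eqref{Sbound} with $\ell=1/n$, we obtain $\Theta(J)\le4nM^2$ for every $J$. Now use \eqref{ZD}.

(ii) By \eqref{scale} we may assume $|v|=1$. If $AM>\varepsilon_0$ the inequality is trivial, since its left-hand side is at most $4M$. If $AM\le\varepsilon_0$, we may take $n=1$ above. We have
$$\|\delta_vu\|_{L^2}^2=2M-2\re\int w_v\,dx,\qquad\frac d{dt}\int w_v\,dx=-i\int(\delta_vV)w_v\,dx.$$
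By Lemma \ref{Lsym} with $\chi=1$, the last integral is $O(A(Z+D_v))$. By \eqref{ZD}, the time integral of this bound is $O(AM^2)$.
\end{proof}

\section{Scattering results}

We now combine Corollary \ref{Cor} with the endpoint Strichartz estimate. The parts of $K$ near the origin and near infinity are small in $L^{N/2,\infty}$, and the remaining part is controlled by $Z$.

\begin{proof}[Proof of Theorem \ref{T1}]
{\bf Step 1.} We estimate the nonlinearity. Let $\varepsilon>0$. By $(K_2)$ with $\gamma<2$ and by $(K_3)$, there exist $R$ and $C_1$, depending on $K$ and $\varepsilon$, such that
$$0\le K(x)\le\varepsilon|x|^{-2}+C_1\mathbf 1_{\{|x|\le R\}}.$$
Put $U=\mathbf 1_{\{|x|\le R\}}*\rho$. By Lemma \ref{LH},
$$\|U\|_{L^2}^2+\|U\|_{L^\infty}^2\le C(R)\iint_{|x-y|\le2R}\rho(x)\rho(y)\,dx\,dy\le C(R)Z.$$
Hence $\|U\|_{L^N}\le C(R)Z^{1/2}$. Since $1/2_*=1/N+1/2$, we get
$$\|Uu\|_{L^{2_*,2}}\lesssim\|Uu\|_{L^{2_*}}\le C(R)M^{1/2}Z^{1/2}.$$
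Together with \eqref{holder} and \eqref{mink}, this gives
\begin{equation}\label{Vu}
\|Vu\|_{L^{2_*,2}}\le C_2\varepsilon M\|u\|_{L^{2^*,2}}+C(K,\varepsilon)M^{1/2}Z^{1/2},
\end{equation}
where $C_2$ depends only on $N$.

{\bf Step 2.} We prove the Strichartz bounds. Let $X(T)=\|u\|_{L^2(-T,T;L^{2^*,2})}$, which is finite by Proposition \ref{local}. By Proposition \ref{str}, \eqref{Vu} and Corollary \ref{Cor}(i),
$$X(T)\le C_3M^{1/2}+C_3\varepsilon M\,X(T)+C(K,\varepsilon,M),$$
with $C_3=C_3(N)$. Choosing $\varepsilon$ so that $C_3\varepsilon M\le1/2$, we obtain $X(T)\le C(K,M)$ for all $T$. The bounds for the other admissible pairs follow by interpolation with the conservation of mass.

{\bf Step 3.} We prove the convergence. By \eqref{Vu} and Step 2, $Vu\in L^2(\R;L^{2_*,2})$. For $t_1<t_2$, Proposition \ref{str} applied to $u(t)-e^{i(t-t_1)\Delta}u(t_1)$ gives
$$\|e^{-it_2\Delta}u(t_2)-e^{-it_1\Delta}u(t_1)\|_{L^2}\lesssim\|Vu\|_{L^2(t_1,t_2;L^{2_*,2})}.$$
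So $e^{-it\Delta}u(t)$ converges in $L^2$ as $t\to\pm\infty$. Its limits are the required states $\varphi^\pm$.
\end{proof}

\section{Decay and asymptotic velocity}

This section contains the proof of Theorem \ref{T3}. For part (ii) we use an observable transported by the free flow, as is usual in linear scattering theory; see \cite{DG}. We put
$$\Omega(a)=\sup_{t\in\R}\ \sup_{|v|\le a}\|\delta_vu(t)\|_{L^2}.$$
By Corollary \ref{Cor}(ii), $\Omega(a)\to0$ as $a\to0$. Averaging $\|\delta_vu(t)\|_{L^2}^2$ over $|v|\le1/\lambda$ gives
\begin{equation}\label{tight}
\sup_{t\in\R}\int_{|\xi|\ge\lambda}|\widehat u(t,\xi)|^2d\xi\lesssim\Omega(1/\lambda)^2\to0\quad\text{as }\lambda\to\infty.
\end{equation}

\begin{proof}[Proof of Theorem \ref{T3}]
(i) For $\tau>0$, equation \eqref{int} gives
$$\|u(t+\tau)-u(t)\|_{L^2}\le\|(e^{i\tau\Delta}-1)u(t)\|_{L^2}+M^{1/2}\int_t^{t+\tau}\|V\|_{L^\infty}dt'.$$
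By \eqref{tight} and \eqref{Vshort}, $u$ is uniformly continuous from $\R$ to $L^2$. Hence the function
$$\mu(t)=\sup_y\|u(t)\|_{L^2(\{|x-y|\le1\})}$$
is uniformly continuous. By Lemma \ref{LH}, $\mu^4\lesssim Z$, so $\mu^4$ is integrable on $\R$. It follows that $\mu(t)\to0$ as $t\to\pm\infty$.

Let $P_\lambda$ be a smooth Fourier multiplier with values in $[0,1]$, equal to $1$ on $|\xi|\le\lambda$ and with compact support. Then $\|P_\lambda u(t)\|_{L^\infty}\le C(\lambda)\mu(t)$. By \eqref{tight}, $\|(1-P_\lambda)u(t)\|_{L^2}$ is small uniformly in $t$ when $\lambda$ is large. This proves the second limit.

(ii) By time reversal it is enough to consider $t\to+\infty$. Let $\chi$ first be a real Schwartz function such that $\widehat\chi$ has compact support. Using \eqref{scale} with $\ell$ large, we may assume that this support lies in $\{|v|\le1/2\}$. We set
$$X(t)=\int\chi\Big(\frac x{2t}\Big)\rho(t,x)\,dx,\qquad Y(t)=\int\chi(\xi)|\widehat u(t,\xi)|^2d\xi.$$

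{\bf Step 1.} We construct the observable. Let $0<a\le1/2$. Let $\psi\ge0$ be smooth and even, supported in $\{|v|\le a\}$, with integral $1$. Put $\beta(\xi)=\int\psi(v)e^{iv\cdot\xi}dv$. For $0\le t\le T$, define
$$\Gamma(t,x,v)=(2\pi)^{-N}\int e^{-iv\cdot\xi}\,\chi\Big(\frac{x+2(T-t)\xi}{2T}\Big)\beta(\xi)\,d\xi.$$
This is a Schwartz function of $(x,v)$, supported in $|v|\le1$. It satisfies
$$\partial_t\Gamma=-2i\nabla_x\cdot\nabla_v\Gamma,\qquad|\Gamma|\le C,\qquad|\nabla_x\Gamma|\le C/T.$$
In this step and the next, $C$ may depend on $\chi$, $\psi$, $K$ and $M$, but not on $t$ or $T$. Let
$$F(t,x,v)=u(t,x+v/2)\,\bar u(t,x-v/2),\qquad Q(t)=\iint\Gamma F\,dx\,dv.$$
In the sense of distributions,
$$\partial_tF=2i\nabla_x\cdot\nabla_vF-i\big(V(x+v/2)-V(x-v/2)\big)F,$$
and $V\in L^1_{\rm loc}(\R;L^\infty)$. Hence $Q$ is absolutely continuous, and
$$Q'(t)=-i\int_{|v|\le1}\int\Gamma(t,x+v/2,v)\,\delta_vV(x)\,w_v(x)\,dx\,dv.$$

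{\bf Step 2.} We estimate the variation of $Q$. We apply Lemma \ref{Lsym} to the inner integral and use \eqref{kbound} and the bound on $\nabla_x\Gamma$. This gives
$$|Q'(t)|\le C\int_{|v|\le1}(Z+D_v)\,dv+\frac CT\iint\la x-y\ra^{-\gamma}\rho(x)\rho(y)\,dx\,dy.$$
By H\"older's inequality and Lemma \ref{LH}, the last integral is at most $CZ^\theta$, where $\theta=\gamma/(\gamma+2)$. Since $Z\in L^1(\R)$, we obtain for $0\le t_0<T$
\begin{equation}\label{Qvar}
|Q(T)-Q(t_0)|\le C\,e(t_0)+CT^{-\theta},\qquad e(t_0)=\int_{t_0}^\infty\int_{|v|\le1}(Z+D_v)\,dv\,dt.
\end{equation}
By Corollary \ref{Cor}(i), $e(t_0)\to0$ as $t_0\to\infty$.

{\bf Step 3.} We compare $Q$ with $X$ and $Y$. We have $\Gamma(T,x,v)=\chi(x/2T)\psi(v)$. For $|v|\le a$ we also have $\|F(T,\cdot,v)-\rho(T)\|_{L^1}\le2M^{1/2}\Omega(a)$. Hence
$$|Q(T)-X(T)|\le2\|\chi\|_{L^\infty}M^{1/2}\Omega(a).$$
Next, $\int F\,dx=\int e^{iv\cdot\xi}|\widehat u|^2d\xi$. For fixed $t_0$, dominated convergence therefore shows that
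$$Q(t_0)\to\int\chi\beta\,|\widehat u(t_0)|^2d\xi\quad\text{as }T\to\infty.$$
Since $1-\beta(\xi)=\frac12\int\psi(v)|e^{iv\cdot\xi}-1|^2dv$, this limit differs from $Y(t_0)$ by at most $\|\chi\|_{L^\infty}\Omega(a)^2$.

We insert these estimates in \eqref{Qvar}. We let $T\to\infty$, then $t_0\to\infty$, and finally $a\to0$. The result is
$$\lim_{t_0\to\infty}\ \limsup_{T\to\infty}|X(T)-Y(t_0)|=0.$$
Thus $X$ and $Y$ converge at $+\infty$ to the same limit.

{\bf Step 4.} We pass to general test functions. The functions $\chi$ considered above are dense among the real continuous functions vanishing at infinity. So the measures $|\widehat u(t,\xi)|^2d\xi$ and $(2t)^N\rho(t,2t\xi)\,d\xi$ converge vaguely to the same measure $\nu^+$. By \eqref{tight}, $\nu^+$ has mass $M$. Both families have mass $M$, so both converge against every bounded continuous function.
\end{proof}

\section{Remarks on long-range potentials}

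When $\gamma\le1$, the weight $\la\tau\ra^{-\gamma}$ in Lemma \ref{Lsign} is no longer integrable. On a bounded time interval, however, the tail of $K$ can be treated as the potential $W$ of Proposition \ref{Pmain}.

\begin{proof}[Proof of Theorem \ref{T4}]
By approximation we may assume $u_0\in H^2$. Let $1<\gamma'<2$ and $R=T^{1/2}$. Put
$$W(x)=\kappa(\max(|x|,R)),\qquad\widetilde K=K-W.$$
The potential $\widetilde K$ vanishes for $|x|\ge R$. It satisfies $(K_1)$, and $(K_2)$ with the exponent $\gamma'$ and the constant $AR^{\gamma'-\gamma}$. The function $W$ is bounded, and $\|\nabla W\|_{L^\infty}\le AR^{-\gamma-1}$.

We apply \eqref{rhobound} with the exponent $\gamma'$, with $J=[-T,T]$ and with
$$\ell^{-1}=\max\Big(1,\big(AMR^{\gamma'-\gamma}/\varepsilon_0\big)^{1/(2-\gamma')}\Big).$$
Since $|\xi|^{3-N}\ge1$ for $|\xi|\le1$, we obtain
\begin{equation}\label{long}
\int_{-T}^T\int_{|\xi|\le1}|\widehat\rho|^2d\xi\,dt\le C(K,M,\gamma')\Big(T^{\frac{\gamma'-\gamma}{2(2-\gamma')}}+T^{\frac{1-\gamma}2}\Big).
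\end{equation}
The first exponent tends to $(1-\gamma)/2$ as $\gamma'\to1$.

Finally, let $\phi\ge0$ be a nonzero smooth function supported in $\{|\xi|\le1/4\}$, and let $g=|\widehat\phi|^2$. Then $g\ge0$, $g$ has a positive lower bound on $\{|x|\le2\}$, and $\widehat g$ is bounded and supported in the unit ball. Therefore
$$\sup_y\Big(\int_{|x-y|\le1}\rho\,dx\Big)^2\lesssim\iint g(x-x')\rho(x)\rho(x')\,dx\,dx'\lesssim\int_{|\xi|\le1}|\widehat\rho|^2d\xi.$$
The theorem follows from \eqref{long} with $\gamma'$ close to $1$.
\end{proof}

\end{document}
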